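\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\tL}{\widetilde{\Lambda}}

\title{The Dimension of Birkhoff Attractors via Stretching of Continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dissipative map of the annulus has a smallest invariant continuum separating the two ends, its Birkhoff attractor. We show that this continuum has Hausdorff dimension strictly larger than one, near each of its points, as soon as it carries two different rotation numbers. No twist, hyperbolicity or genericity is assumed, and the only regularity we need is that the inverse map be Lipschitz. For twist maps we also give an explicit lower bound, which survives in the conservative limit. For the dissipative standard map we determine the dimension up to an error which vanishes for large kicks. The main tool is a uniform stretching property of the subcontinua of the attractor.
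\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}

Let $\A=\R/\Z\times\R$ be the annulus, with coordinates $(x,y)$ and its flat metric, and put $\A_M=\R/\Z\times[-M,M]$. A homeomorphism $f$ of $\A$, isotopic to the identity, is called dissipative if there are $M>0$ and $\delta\in(0,1)$ such that
\begin{equation*}
f(\A_M)\subset\operatorname{int}\A_M,\qquad
\operatorname{Area}(f(E))\leq\delta\operatorname{Area}(E)\quad\text{for all Borel sets }E\subset\A_M .
\end{equation*}
The compact set $\Lambda_0=\bigcap_{n\geq0}f^n(\A_M)$ then has zero area. Its complement consists of two open annuli, $U^+$ above and $U^-$ below.

\begin{defn}
The Birkhoff attractor of $f$ is the set $\Lambda:=\overline{U^+}\cap\overline{U^-}$.
\end{defn}

Fix a lift $F:\R^2\to\R^2$ of $f$, and write $\pi(x,y)=x$. The function $\pi\circ F-\pi$ descends to $\A$. Its integrals against the invariant probability measures on $\Lambda$ form a compact interval $[\rho^-,\rho^+]$, the rotation interval of $\Lambda$.

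Birkhoff \cite{bir32} introduced these sets and discovered that one may have $\rho^-<\rho^+$. In that case $\Lambda$ is far from being a curve in the topological sense: it is an indecomposable continuum \cite{cha34,barGil91}. It has zero area, and its Hausdorff dimension is at least $1$ because it is connected. The problem we address is whether the dimension must be larger than $1$, that is, whether every Birkhoff attractor with a non-trivial rotation interval is a fractal. To the best of our knowledge this was not known, even for smooth twist maps. The answer is positive.

\begin{thm}\label{thm:A}
Let $f$ be a dissipative homeomorphism of $\A$ whose inverse is locally Lipschitz, and assume $\rho^-<\rho^+$. There exists $s>0$ such that:
\begin{itemize}
\item[i)] every path from $U^+$ to $U^-$ meets $\Lambda$ in a set of positive $s$-dimensional Hausdorff measure;
\item[ii)] every non-empty open subset of $\Lambda$ has positive $(1+s)$-dimensional Hausdorff measure.
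\end{itemize}
In particular $\dim_H\Lambda>1$.
\end{thm}

\begin{rem}
The prime end rotation numbers of the two sides of $\Lambda$ belong to $[\rho^-,\rho^+]$, see \cite{mat12}. The Theorem thus applies whenever the classical upper and lower rotation numbers differ. Some assumption of this kind is needed: we check in the Appendix that $\dim_H\Lambda=1$ for smooth maps of zero entropy.
\end{rem}

The proof rests on the following property, which holds for homeomorphisms. In the universal cover, every sufficiently wide subcontinuum of the attractor is stretched by the dynamics at a definite linear rate (Proposition \ref{prp:stretch}).

The exponent $s$ obtained in this way is not explicit. For twist maps (Definition \ref{defn:twist}) it can be read off two finite pieces of orbit.

\begin{defn}\label{defn:hump}
Let $\omega\in\R$, let $z_0,\dots,z_m$ be a segment of an orbit of $F$, and put $u_n=\pi(z_n)-n\omega$. The segment is an $\omega$-hump of length $m$ if $\max_n u_n>\max(u_0,u_m)+3$. It is an $\omega$-dip of length $m$ if $\min_n u_n<\min(u_0,u_m)-3$.
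\end{defn}

\begin{thm}\label{thm:B}
Let $f$ be a dissipative twist map, and let $L\geq2$ be a Lipschitz constant for $F^{-1}$ on $\R\times[-M,M]$. Assume that $\rho^-<\omega<\rho^+$, and that $F$ has an $\omega$-hump and an $\omega$-dip of length at most $m$. Then
\begin{equation*}
\dim_H\Lambda\geq1+\frac{\log2}{5m\log L}.
\end{equation*}
\end{thm}

The two segments need not lie on the attractor, and the bound does not involve $\delta$. It therefore persists when the dissipation tends to zero.

\begin{cor}\label{cor:conservative}
Let $f_0$ be an area-preserving $C^1$ twist diffeomorphism with a Birkhoff region of instability, bounded by invariant graphs of rotation numbers $\omega^-<\omega^+$. Fix $\omega\in(\omega^-,\omega^+)$ and $M>0$. There exist $s>0$ and a neighbourhood $\mathcal U$ of $f_0$, for $C^1$ convergence on compact sets, with the following property. If $f\in\mathcal U$ is a dissipative twist map with trapping annulus $\A_M$, and $\rho^-<\omega<\rho^+$ for the lift close to that of $f_0$, then $\dim_H\Lambda\geq1+s$.
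\end{cor}

The method of Theorem \ref{thm:B} is asymptotically sharp on the dissipative standard map
\begin{equation}\label{eq:standard}
F_{K,\delta}(x,y)=(x+\delta y+K\sin2\pi x,\ \delta y+K\sin2\pi x).
\end{equation}

\begin{thm}\label{thm:C}
For all $K\geq3$ and all $\delta\in(0,1)$, the Birkhoff attractor of the map (\ref{eq:standard}) satisfies
\begin{equation*}
1+\frac{\log(K-1)}{\log(10K/\delta)}\ \leq\ \dim_H\Lambda\ \leq\ 1+\frac{\log(10K)}{\log(10K/\delta)}.
\end{equation*}
\end{thm}

The two bounds differ by $O(1/\log K)$, uniformly in $\delta$. For fixed $\delta$ the dimension tends to $2$ as $K\to\infty$.
\vspace{0.3cm}

Section \ref{sec:prerequisites} collects what we need about Birkhoff attractors, planar continua and Hausdorff measures. In Section \ref{sec:gates} we attach to each periodic point of $\Lambda$ a disc that wide subcontinua have to cross. In Section \ref{sec:proofA} we deduce the stretching property and Theorem \ref{thm:A}. The results on twist maps are proved in Section \ref{sec:proofB}. The Appendix contains an upper bound in terms of entropy.

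\subsection{Relations to other work}

The basic theory of Birkhoff attractors of twist maps is due to Birkhoff \cite{bir32}, Charpentier \cite{cha34} and Le Calvez \cite{leC88}. Bernardi, Florio and Leguil \cite{bfl} studied them for dissipative billiards. Arnaud, Humili\`ere and Viterbo \cite{ahv} extended the notion to conformally symplectic maps in higher dimensions.

The work closest to Theorem \ref{thm:A} is that of Passeggi, Potrie and Sambarino \cite{pps18}. They proved that an attracting circloid, or a Birkhoff attractor, with a non-trivial rotation interval forces positive topological entropy. Passeggi and Tal \cite{pasTal} later found much more general criteria for rotational horseshoes. The idea of using neighbourhoods of two periodic points with different rotation numbers as the walls of a horseshoe comes from these papers. Positive entropy alone does not give Theorem \ref{thm:A}, since a horseshoe may have arbitrarily small dimension. We need a Cantor family of non-trivial continua lying inside $\Lambda$. Once the stretching property is available, we extract this family as in the theory of topological horseshoes of Kennedy and Yorke \cite{kenYor01}.
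\vspace{0.2cm}

The barriers of Section \ref{sec:proofB} are a geometric form of the sub- and supersolutions of monotone recurrence relations. Building them from translates of orbits which change their speed is an idea of Angenent \cite{ang90}. He uses them to trap orbits, whereas we use them to trap subcontinua of $\Lambda$. The coding in the proof of Theorem \ref{thm:C} is the one familiar from the anti-integrable limit of Aubry and Abramovici \cite{aubAbr90}.

\section{Technical prerequisites}\label{sec:prerequisites}

\subsection{Birkhoff attractors}\label{sec:attractors}

Let $f$ be dissipative, and put $O^\pm=\{\pm y>M\}$. Since $f$ fixes the two ends of $\A$, the trapping condition gives $\overline{O^\pm}\subset f(O^\pm)$. The open annuli $f^n(O^\pm)$, $n\in\Z$, thus increase with $n$, and
\begin{equation}\label{eq:basins}
U^\pm=\bigcup_{n\geq0}f^n(O^\pm).
\end{equation}
The set $\Lambda$ is compact, satisfies $f(\Lambda)=\Lambda$, and is contained in $\Lambda_0\subset\operatorname{int}\A_M$.

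As $\Lambda_0$ has empty interior, $\overline{U^+}\cup\overline{U^-}=\A$. Hence every path from $U^+$ to $U^-$ meets $\Lambda$, and $\Lambda$ is connected by the unicoherence of the sphere. The complement of $\Lambda$ is the disjoint union of the open sets $\A\setminus\overline{U^\mp}$. Each of them contains $U^\pm$ as a dense subset, so it is connected and its boundary is $\Lambda$. In other words, $\Lambda$ is a cofrontier: a continuum whose complement has two components, one containing each end, and which is the boundary of both.

\begin{thm}[Barge--Gillette \cite{barGil91}]\label{thm:BG}
Let $\Lambda$ be a cofrontier, invariant under a homeomorphism of $\A$ isotopic to the identity, with lift $F$. If $p/q$ lies between the rotation numbers of two points of $\Lambda$, then $F^q(z)=z+(p,0)$ for some lift $z$ of a point of $\Lambda$.
\end{thm}

The numbers $\rho^\pm$ are attained by ergodic measures, so they are rotation numbers of points of $\Lambda$. The Theorem therefore applies to all rationals in $(\rho^-,\rho^+)$.

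\begin{nota}
We write $S=\R\times[-M,M]$, and $\tL\subset S$ for the preimage of $\Lambda$. For $E\subset\R^2$ and $j\in\Z$ we abbreviate $E+(j,0)$ to $E+j$. The map $F$ commutes with these translations, and $\tL$ is invariant under them.
\end{nota}

\subsection{Continua in a strip}

A continuum is a non-empty compact connected set. We use three standard facts of plane topology. Here $a<b$.
\begin{itemize}
\item[(C1)] A continuum $C\subset\R^2$ with $\pi(C)\supset[a,b]$ has a subcontinuum $C'$ with $\pi(C')=[a,b]$.
\item[(C2)] If a compact subset of $[a,b]\times[-M,M]$ meets every path in this rectangle from the top side to the bottom side, then it contains a continuum meeting the two other sides. In particular, $\tL$ contains a continuum $C$ with $\pi(C)=[a,b]$.
\item[(C3)] A continuum $C\subset S$ with $\pi(C)\supset[a,b]$ meets every path in $(a,b)\times\R$ going from $\{y\geq M\}$ to $\{y\leq-M\}$.
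\end{itemize}

\subsection{Hausdorff measures}

We denote by $\Hm^s$ the $s$-dimensional Hausdorff measure. The next statement is a special case of Eilenberg's inequality \cite[2.10.25]{fed69}.

\begin{lem}\label{lem:slice}
Let $E\subset\R^2$ be a Borel set. If $\Hm^s(E\cap l)>0$ for all the lines $l$ parallel to, and contained in, some open strip, then $\Hm^{1+s}(E)>0$.
\end{lem}

If $f^{-1}$ is locally Lipschitz, then by periodicity $F^{-1}$ is $L$-Lipschitz on $S$ for some $L\geq2$. The regularity of $f$ enters our lower bounds only through the following Lemma.

\begin{lem}\label{lem:coding}
Let $\mathcal D$ be a set of $d\geq2$ symbols, and let $T\geq1$, $T_0\geq0$ be integers. Let $E\subset\tL$. Assume that to each sequence $\sigma=(\sigma_1,\sigma_2,\dots)$ of symbols corresponds a point $z_\sigma\in E$, in such a way that
\begin{equation*}
\big|F^{-T_0-kT}(z_\sigma)-F^{-T_0-kT}(z_\tau)\big|\geq\tfrac12
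\end{equation*}
whenever $k$ is the first index with $\sigma_k\neq\tau_k$. Then $\Hm^s(E)>0$ for $s=\frac{\log d}{T\log L}$.
\end{lem}

\begin{proof}
Define the distance between $\sigma$ and $\tau$ to be $L^{-kT}$, with $k$ as in the statement. A set of diameter $L^{-kT}$ lies in a cylinder of length $k-1$, whose uniform Bernoulli measure is $d^{1-k}=d\,(L^{-kT})^s$. The space of sequences thus has positive $\Hm^s$-measure. Since $\tL$ is invariant, we have $|z_\sigma-z_\tau|\geq\frac12L^{-T_0}L^{-kT}$. So $z_\sigma\mapsto\sigma$ is a Lipschitz map from a subset of $E$ onto that space.
\end{proof}

\section{Setup: gates at periodic points}\label{sec:gates}

In this section $f$ is any dissipative homeomorphism. A small disc centred on $\Lambda$ meets both $U^+$ and $U^-$, so wide subcontinua of $\tL$ have to pass through its lifts. If the centre is periodic, the next Lemma shows that after one period the continuum passes through the expected lift again, up to an error of one unit. The size of this error does not depend on the period.

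\begin{lem}\label{lem:gate}
Let $q\geq1$ and $p$ be integers, and let $z\in\tL$ be a fixed point of $G:=F^q-(p,0)$. There exist a closed disc $J$ centred at $z$ and $R_0>0$ such that the following holds for all $R\geq R_0$. One has $\pi(J\cup G(J))\subset(-R,R)$, and for every continuum $C\subset\tL$ and every $j\in\Z$:
\begin{itemize}
\item[i)] if $\pi(C)\supset[j-R,j+R]$, then $C$ meets $J+j$;
\item[ii)] if $C$ meets $G(J)+j$ and $\max\pi(C)\geq j+1+R$, then $C$ meets $J+j+1$;
\item[iii)] if $C$ meets $G(J)+j$ and $\min\pi(C)\leq j-1-R$, then $C$ meets $J+j-1$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $J\subset\operatorname{int}S$ so small that $Z:=J\cup G(J)$ has diameter less than $1$. The set $Z$ is connected, since both pieces contain $z$. It lies in $S$, and it is disjoint from $Z\pm1$. Let $D\subset\A$ be the projection of $J$.

The centre of $D$ belongs to $\overline{U^+}$, and $D$ misses $O^+$. By (\ref{eq:basins}) there is a smallest integer $n\geq1$ such that $f^n(O^+)$ meets $D$. Since $f^{n-q}(O^+)\subset f^{n-1}(O^+)$, we obtain
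\begin{equation}\label{eq:firstHit}
f^n(O^+)\cap f^q(D)=f^q\big(f^{n-q}(O^+)\cap D\big)=\emptyset .
\end{equation}
The open set $f^n(O^+)$ is connected and contains $\overline{O^+}$. It thus contains a simple arc $r^+$ from the circle $\{y=M\}$ to $D$, which meets this circle and $D$ only at its endpoints. This arc lies in $U^+\cap\A_M$, and by (\ref{eq:firstHit}) it misses $f^q(D)$. In the same way we find an arc $r^-\subset U^-\cap\A_M$ from $\{y=-M\}$ to $D$, with the analogous properties.

The arcs $r^\pm$ are disjoint. Joining their endpoints by a chord of $D$, we get a simple arc crossing $\A_M$. Let $\ell$ be the lift of this arc whose chord lies in $J$. The arcs $\ell+j$ are pairwise disjoint. Each of them divides $S$ into a left and a right part, and $\ell+j$ lies to the left of $\ell+j+1$. As $r^\pm$ miss $\Lambda$,
\begin{equation}\label{eq:onlyDisc}
\tL\cap(\ell+j)\subset J+j .
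\end{equation}
Take $R_0$ with $\pi(\ell\cup Z)\subset(-R_0,R_0)$. A continuum as in \textit{i)} has points on both sides of $\ell+j$, so \textit{i)} follows from (\ref{eq:onlyDisc}).

We claim that $Z$ misses $\ell+1$ and $\ell-1$. Their chords lie in $Z\pm1$, which is disjoint from $Z$. Their other points project to $(r^+\cup r^-)\setminus D$, which is disjoint from the projection $D\cup f^q(D)$ of $Z$. This proves the claim. Since $Z$ is connected and meets $\ell$, it lies to the left of $\ell+1$ and to the right of $\ell-1$.

A continuum as in \textit{ii)} therefore has points on both sides of $\ell+j+1$, and one as in \textit{iii)} has points on both sides of $\ell+j-1$. We conclude again by (\ref{eq:onlyDisc}).
\end{proof}

\begin{rem}
The arcs $r^\pm$ may wind many times around the annulus, and we have no control on $R_0$. Nor do we ask the arcs attached to two different periodic points to be disjoint. Neither will matter, because each end of a wide continuum is followed by means of its own gate.
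\end{rem}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

\subsection{The stretching property}

\begin{prp}\label{prp:stretch}
Let $f$ be a dissipative homeomorphism with $\rho^-<\rho^+$. There exist integers $p$ and $q,R\geq1$ such that every continuum $C\subset\tL$ with $\pi(C)\supset[-2R,2R]$ satisfies
\begin{equation*}
\pi\big(F^{nq}(C)\big)\supset[np,\,np+n]\qquad\text{for all }n\geq0 .
\end{equation*}
\end{prp}

\begin{proof}
Choose $p$ and $q\geq1$ with $\rho^-<\frac{p-1}{q}<\frac{p+2}{q}<\rho^+$. By Theorem \ref{thm:BG}, both
\begin{equation*}
G_1:=F^q-(p-1,0)\qquad\text{and}\qquad G_2:=F^q-(p+2,0)
\end{equation*}
have a fixed point in $\tL$. Let $J_1$ and $J_2$ be the discs given by Lemma \ref{lem:gate}, and let $R$ be an integer which is large enough for both.

Assume that a continuum $C'\subset\tL$ meets $J_1+i$ and $J_2+j$, where $j-i\geq2R$. Then $F^q(C')$ meets $G_1(J_1)+i+p-1$ and $G_2(J_2)+j+p+2$. It follows that
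\begin{align*}
\max\pi(F^q(C'))&\geq j+p+2-R\geq i+p+R,\\
\min\pi(F^q(C'))&\leq i+p-1+R\leq j+p+1-R .
\end{align*}
By part \textit{ii)} of Lemma \ref{lem:gate} for $J_1$, and part \textit{iii)} for $J_2$, the continuum $F^q(C')$ meets $J_1+i+p$ and $J_2+j+p+1$. The difference of the two indices has increased, so the argument can be repeated.

Let now $C$ be as in the statement. By part \textit{i)} it meets $J_1-R$ and $J_2+R$. By induction, $F^{nq}(C)$ meets $J_1-R+np$ and $J_2+R+np+n$. The first disc lies in $\{x<np\}$ and the second in $\{x>np+n\}$.
\end{proof}

\subsection{A Cantor set on every crossing path}

We keep the integers of Proposition \ref{prp:stretch}, and set
\begin{equation*}
I=[-2R,2R],\quad N=8R+1,\quad T=Nq,\quad d_0=Np+2R,\quad d_1=Np+6R+1 .
\end{equation*}
The intervals $I+d_0$ and $I+d_1$ lie in $[Np,Np+N]$, at distance $1$ from each other. For a sequence $\sigma=(\sigma_1,\sigma_2,\dots)$ of zeros and ones we define
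\begin{equation*}
I_0^\sigma=I,\qquad I_k^\sigma=I-(d_{\sigma_1}+\dots+d_{\sigma_k}).
\end{equation*}
If $k$ is the first index at which $\sigma$ and $\tau$ differ, then $I_k^\sigma$ and $I_k^\tau$ are at distance $1$.

\begin{lem}\label{lem:cantor}
Let $\gamma$ be a path from $U^+$ to $U^-$. There exist a lift $\tilde\gamma$ and an integer $T_0\geq0$ such that for every $\sigma$ there is a point $z_\sigma\in\tilde\gamma\cap\tL$ with
\begin{equation}\label{eq:itinerary}
\pi\big(F^{-T_0-kT}(z_\sigma)\big)\in I_k^\sigma\qquad\text{for all }k\geq0 .
\end{equation}
\end{lem}

\begin{proof}
Extend $\gamma$, inside $U^+$ and $U^-$, to a path $\Gamma$ from $O^+$ to $O^-$. No new intersection with $\Lambda$ is created. For $n$ large, some lift $\tilde\Gamma$ is contained in $(np,np+n)\times\R$. Let $\tilde\gamma\subset\tilde\Gamma$ be the corresponding lift of $\gamma$, and put $T_0=nq$.

Fix $\sigma$ and an integer $\nu\geq1$. By (C2) there is a continuum $C_\nu\subset\tL$ with $\pi(C_\nu)=I_\nu^\sigma$. Suppose that $1\leq k\leq\nu$ and that we have a continuum $C_k\subset\tL$ with $\pi(C_k)=I_k^\sigma$. Proposition \ref{prp:stretch}, applied to an integer translate of $C_k$, gives
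\begin{equation*}
\pi\big(F^T(C_k)\big)\supset I_k^\sigma+d_{\sigma_k}=I_{k-1}^\sigma .
\end{equation*}
By (C1) there is a continuum $C_{k-1}\subset F^T(C_k)$ with $\pi(C_{k-1})=I_{k-1}^\sigma$. After $\nu$ steps we reach a continuum $C_0$ with $\pi(C_0)=I$.

By Proposition \ref{prp:stretch} and (C3), the continuum $F^{T_0}(C_0)$ meets $\tilde\Gamma$, necessarily at a point of $\tilde\gamma\cap\tL$. This point satisfies (\ref{eq:itinerary}) for $k\leq\nu$. These conditions are closed and $\tilde\gamma\cap\tL$ is compact, so some point satisfies all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $s=\frac{\log2}{T\log L}$, a number which does not depend on the path. The points $z_\sigma$ of Lemma \ref{lem:cantor} satisfy the assumption of Lemma \ref{lem:coding}, so $\Hm^s(\tilde\gamma\cap\tL)>0$. The covering map is a local isometry, and \textit{i)} follows.

For \textit{ii)}, consider an arbitrarily small open round disc $B$ centred at a point of $\Lambda$. It contains a segment with one endpoint in $U^+$ and the other in $U^-$. These two sets are open, so all the small translates of the segment have the same property. By \textit{i)} and Lemma \ref{lem:slice}, we get $\Hm^{1+s}(\Lambda\cap B)>0$.
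\end{proof}

\section{Barriers and the proof of Theorem \ref{thm:B}}\label{sec:proofB}

\subsection{Barriers and continua}

\begin{defn}\label{defn:twist}
We say that $f$ is a twist map if, for every $x$, the function $y\mapsto\pi F(x,y)$ is strictly increasing and the function $y\mapsto\pi F^{-1}(x,y)$ is strictly decreasing.
\end{defn}

For a $C^1$ diffeomorphism both conditions follow from $\partial_y(\pi\circ F)>0$.

\begin{defn}
Let $(A_n)$ be a sequence in $\R^2$, indexed by an interval of $\Z$, and put $a_n=\pi(A_n)$. It is a left barrier if, for all consecutive indices,
\begin{equation}\label{eq:barrier}
\pi F(A_n)\leq a_{n+1}\qquad\text{and}\qquad\pi F^{-1}(A_{n+1})\leq a_n .
\end{equation}
A right barrier $(B_n)$, with $b_n=\pi(B_n)$, is defined by the opposite inequalities.
\end{defn}

Orbits are barriers of both kinds.

\begin{lem}\label{lem:corridor}
Let $f$ be a dissipative twist map. Let $(A_n)$ and $(B_n)$, $n_0\leq n\leq0$, be a left and a right barrier with $a_n<b_n$ for all $n$. Assume that $A_{n_0}\in\{y\geq M\}$ and $B_{n_0}\in\{y\leq-M\}$. Then for every $x\in[a_0,b_0]$ there is $z\in\tL$ such that
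\begin{equation*}
\pi(z)=x,\qquad\pi F^n(z)\in[a_n,b_n]\quad\text{for }n_0\leq n\leq0 .
\end{equation*}
\end{lem}

\begin{proof}
We construct continua $C_n\subset\tL$ with $\pi(C_n)=[a_n,b_n]$ and $C_{n+1}\subset F(C_n)$. We also require that $C_n$ meet the closed vertical half-line going down from $A_n$, and the one going up from $B_n$. Any point of $C_0$ with abscissa $x$ will then do.

The continuum $C_{n_0}$ is given by (C2); it meets both half-lines because it lies in $S$. Assume $C_n$ is constructed. By the twist condition and the first inequality in (\ref{eq:barrier}), the half-line below $A_n$ is mapped into $\{x\leq a_{n+1}\}$. Likewise the half-line above $B_n$ is mapped into $\{x\geq b_{n+1}\}$. By (C1) there is a continuum $C_{n+1}\subset F(C_n)$ with $\pi(C_{n+1})=[a_{n+1},b_{n+1}]$.

Let $w\in C_{n+1}$ have abscissa $a_{n+1}$. As $F^{-1}(w)\in C_n$, the second inequality in (\ref{eq:barrier}) gives
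\begin{equation*}
\pi F^{-1}(w)\geq a_n\geq\pi F^{-1}(A_{n+1}).
\end{equation*}
By the twist condition for $F^{-1}$, the point $w$ is not above $A_{n+1}$. The argument at $B_{n+1}$ is symmetric.
\end{proof}

From now until the end of the proof of Theorem \ref{thm:B}, we work under its assumptions. We call a real sequence $(c_n)_{n\in\Z}$ admissible if $|c_{n+1}-c_n-\omega|\leq1/m$ for all $n$.

\begin{lem}\label{lem:follow}
For every admissible sequence there are a left and a right barrier, indexed by $\Z$, such that
\begin{equation*}
c_n-4<a_n\leq c_n-1,\qquad c_n+1\leq b_n<c_n+4 .
\end{equation*}
\end{lem}

\begin{proof}
Index the hump as $z_{-m_1},\dots,z_{m_2}$, so that $\pi(z_i)-i\omega$ is maximal at $i=0$. We have $1\leq m_1,m_2\leq m$. After an integer translation, $h:=\pi(z_0)$ belongs to $(-3,-2]$. For each $k\in\Z$ consider the orbit segment
\begin{equation*}
Z^k_n:=z_{n-k}+(\lfloor c_k\rfloor,0),\qquad k-m_1\leq n\leq k+m_2 .
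\end{equation*}
Since $|n-k|\leq m$, admissibility gives
\begin{equation*}
\pi(Z_n^k)\leq h+(n-k)\omega+c_k\leq h+c_n+1 .
\end{equation*}
At the two ends of the segment, Definition \ref{defn:hump} improves this to $\pi(Z_n^k)<h+c_n-2$. On the other hand $\pi(Z_n^n)>h+c_n-1$.

Let $A_n$ be a point of largest abscissa among the finitely many $Z_n^k$. Then $c_n-4<a_n\leq c_n-1$, and $A_n$ is not an end of its segment. Hence $F^{\pm1}(A_n)$ is one of the points $Z^k_{n\pm1}$, and $\pi F^{\pm1}(A_n)\leq a_{n\pm1}$. These are the inequalities (\ref{eq:barrier}). The right barrier is built from the dip in the same way, with minima and ceilings.
\end{proof}

To apply Lemma \ref{lem:corridor} we must connect these barriers to the outside of $S$. This is where the definition of $\Lambda$ is used.

\begin{lem}\label{lem:entrance}
There exist an integer $t_0$ and a constant $W$ with the following property. Let $(A_n)$ be the left barrier associated to an admissible sequence, and assume $c_{n+1}-c_n=\omega+1/m$ for $n_0\leq n<n_0+t_0$. Then there is a left barrier $(A'_n)_{n\geq n_0}$ such that
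\begin{equation*}
A'_{n_0}\in\{y>M\},\qquad A_n'=A_n\ \text{ for }n\geq n_0+t_0,\qquad|\pi(A'_n)-c_n|\leq W\ \text{ for }n\geq n_0 .
\end{equation*}
The same holds for right barriers, with the slope $\omega-1/m$ and the half-plane $\{y<-M\}$.
\end{lem}

\begin{proof}
As $\rho^-<\omega$, there are $w\in\tL$ and $l\geq1$ with
\begin{equation*}
\pi F^l(w)-\pi(w)<l\omega-4 .
\end{equation*}
This is an open condition and $\Lambda\subset\overline{U^+}$, so we may replace $w$ by a lift of a point of $U^+$. By (\ref{eq:basins}), $F^{-r}(w)\in\{y>M\}$ for some $r\geq0$. Let $t_0\geq r+l$.

Put $n_1=n_0+r$, $E_n=F^{n-n_1}(w)+(j,0)$ and $e_n=\pi(E_n)$, where $j\in\Z$ is chosen so that $a_{n_1}\leq e_{n_1}<a_{n_1}+1$. In particular $c_{n_1}-4<e_{n_1}<c_{n_1}$, and
\begin{equation*}
e_{n_1+l}<c_{n_1}+l\omega-4\leq c_{n_1+l}-4<a_{n_1+l}.
\end{equation*}
There is thus an integer $t\in[n_1,n_1+l)$ with $e_t\geq a_t$ and $e_{t+1}<a_{t+1}$. Set $A'_n=E_n$ for $n_0\leq n\leq t$, and $A'_n=A_n$ for $n>t$. At the junction we have
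\begin{equation*}
\pi F(E_t)=e_{t+1}\leq a_{t+1},\qquad\pi F^{-1}(A_{t+1})\leq a_t\leq e_t ,
\end{equation*}
so $(A_n')$ is a left barrier. The differences $e_n-c_n$, for $n_0\leq n\leq t$, are bounded in terms of $w$, $r$, $l$ and $\omega$ only. For right barriers one uses $\omega<\rho^+$ and $\Lambda\subset\overline{U^-}$, and enlarges $t_0$ and $W$ if necessary.
\end{proof}

\subsection{The proof of Theorem \ref{thm:B}}

\begin{proof}
To a sequence $\sigma$ of signs we associate the admissible sequence $c^\sigma$ defined by $c^\sigma_n=n\omega$ for $n\geq0$, and
\begin{equation*}
c^\sigma_{n+1}-c^\sigma_n=\omega+\sigma_k/m\qquad\text{for }-5mk\leq n<-5m(k-1),\quad k\geq1 .
\end{equation*}
Fix $\nu\geq1$. Let $c^-$ and $c^+$ agree with $c^\sigma$ for $n\geq-5m\nu$, and have the constant slopes $\omega+1/m$ and $\omega-1/m$, respectively, before that time. Then $c^-\leq c^+$, and $c_n^+-c_n^-\to+\infty$ as $n\to-\infty$.

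Lemma \ref{lem:follow} provides a left barrier along $c^-$ and a right barrier along $c^+$, and $a_n<b_n$ for all $n$. Choose $n_0$ so negative that $c_n^+-c_n^->2W$ for all $n\leq n_0+t_0$, and modify both barriers by Lemma \ref{lem:entrance}. They remain ordered, and are unchanged for $n\geq-5m\nu$. By Lemma \ref{lem:corridor}, for each $x\in[-1,1]$ there is a point $z\in\tL\cap\pi^{-1}(x)$ with
\begin{equation*}
|\pi F^n(z)-c_n^\sigma|\leq4\qquad\text{for }-5m\nu\leq n\leq0 .
\end{equation*}
By compactness, some $z_\sigma\in\tL\cap\pi^{-1}(x)$ satisfies this inequality for all $n\leq0$.

If $k$ is the first index at which $\sigma$ and $\tau$ differ, then $|c^\sigma_{-5mk}-c^\tau_{-5mk}|=10$. The points $F^{-5mk}(z_\sigma)$ and $F^{-5mk}(z_\tau)$ are thus at distance at least $2$. We conclude by Lemma \ref{lem:coding}, with $d=2$ and $T=5m$, and by Lemma \ref{lem:slice}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conservative}]
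By a theorem of Birkhoff (see \cite[Chapter I]{her83}), a region of instability contains orbits going from any neighbourhood of one boundary graph to any neighbourhood of the other, in both directions. Take an orbit segment going from very near the graph of rotation number $\omega^+$ to very near the other graph, and prolong it at both ends. The quantity $\pi(z_n)-n\omega$ increases by more than $3$ along the initial part, and decreases by more than $3$ along the final part. This is an $\omega$-hump. A segment going the other way gives an $\omega$-dip.

The inequalities in Definition \ref{defn:hump} are strict, so every map close to $f_0$ has a hump and a dip of the same lengths. The constant $L$ can be chosen uniformly in a $C^1$-neighbourhood of $f_0$, and Theorem \ref{thm:B} applies.
\end{proof}

\subsection{The proof of Theorem \ref{thm:C}}

\begin{proof}
The map $F=F_{K,\delta}$ has Jacobian $\delta$, and $\pi F^{-1}(x,y)=x-y$. It lifts a dissipative twist map, for any integer $M>K/(1-\delta)$. Bounding the operator norm by the Euclidean norm of the matrix, we find
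\begin{equation*}
\|DF\|\leq10K,\qquad\|(DF)^{-1}\|=\|DF\|/\delta\leq10K/\delta=:L .
\end{equation*}

We begin with the lower bound. Let $(j_n)$ and $(v_n)$ be sequences of integers such that
\begin{equation}\label{eq:kicks}
j_{n+1}=j_n+v_{n+1},\qquad|v_{n+1}-\delta v_n|\leq K .
\end{equation}
The sine in (\ref{eq:standard}) equals $\pm1$ at $j_n\pm\frac14$. It follows that $A_n=(j_n-\frac14,v_n)$ is a left barrier, and $B_n=(j_n+\frac14,v_n)$ a right barrier.

Let $\mathcal D=\Z\cap[-K/2,K/2]$, a set with more than $K-1$ elements. Fix a sequence $\sigma$ in $\mathcal D$ and $\nu\geq1$. Put $w_0=M$ and $w_{i+1}=\lfloor\delta w_i\rfloor$, so that $w_r=0$ for some $r$. Consider the two lists
\begin{equation*}
(w_0,\dots,w_r,\sigma_\nu,\dots,\sigma_1),\qquad(-w_0,\dots,-w_r,\sigma_\nu,\dots,\sigma_1)
\end{equation*}
as sequences $(v_n)$ ending at $n=0$, with $j_0=0$ in both cases. Both satisfy (\ref{eq:kicks}). We take the left barrier given by the first list and the right barrier given by the second. The two sequences $(j_n)$ agree for $n\geq-\nu$, and before that time the first is not larger than the second. Thus Lemma \ref{lem:corridor} applies.

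Letting $\nu\to\infty$ we obtain, for each $|x|\leq\frac14$, a point $z_\sigma\in\tL\cap\pi^{-1}(x)$ with
\begin{equation*}
|\pi F^{-k}(z_\sigma)+\sigma_1+\dots+\sigma_k|\leq\tfrac14\qquad\text{for all }k\geq1 .
\end{equation*}
Lemma \ref{lem:coding}, with $T=1$, and Lemma \ref{lem:slice} give the lower bound.

For the upper bound we use the theorem of Douady and Oesterl\'e \cite{douOes80}. Let $\alpha_1\geq\alpha_2$ be the singular values of $Df$, and let $t\in(0,1]$. The theorem states that a compact invariant set on which $\sup\alpha_1\alpha_2^t<1$ has Hausdorff dimension at most $1+t$. Here
\begin{equation*}
\alpha_1\alpha_2^t=\alpha_1^{1-t}\delta^t\leq(10K)^{1-t}\delta^t ,
\end{equation*}
which is less than $1$ as soon as $t>\log(10K)/\log(10K/\delta)$.
\end{proof}

\appendix
\section{An upper bound by the entropy}

For smooth maps, a dimension larger than one is only possible in the presence of entropy.

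\begin{prp}
Let $f$ be a dissipative $C^\infty$ diffeomorphism, and let $h$ be the topological entropy of its restriction to $\A_M$. Then
\begin{equation*}
\dim_H\Lambda\leq1+\frac{2h}{\log(1/\delta)}.
\end{equation*}
\end{prp}

\begin{proof}
Fix $\varepsilon>0$. By Yomdin's theorem \cite{yom87}, the exponential growth rate of the length of a smooth curve under a $C^\infty$ map is at most the entropy. For large $n$, the two curves bounding $f^n(\A_M)$ thus have total length at most $e^{(h+\varepsilon)n}$.

The annulus $f^n(\A_M)$ contains $\Lambda$ and has area at most $2M\delta^n$. For large $n$ it therefore contains no disc of radius $r_n=\sqrt{2M\delta^n}$, and every point of $\Lambda$ is within distance $r_n$ of its boundary. Hence $\Lambda$ is covered by at most $e^{(h+\varepsilon)n}/r_n+2$ discs of radius $2r_n$. The sum of the $(1+t)$-th powers of their diameters tends to $0$ when $t>2(h+\varepsilon)/\log(1/\delta)$.
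\end{proof}

\begin{thebibliography}{99}

\bibitem{ang90}
S.~B. Angenent, \emph{Monotone recurrence relations, their Birkhoff orbits and topological entropy}, Ergodic Theory Dynam. Systems 10 (1990), 15--41.

\bibitem{ahv}
M.-C. Arnaud, V. Humili\`ere and C. Viterbo, \emph{Higher dimensional Birkhoff attractors}, with an appendix by M. Zavidovique, preprint (2024).

\bibitem{aubAbr90}
S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D 43 (1990), 199--219.

\bibitem{barGil91}
M. Barge and R.~M. Gillette, \emph{Rotation and periodicity in plane separating continua}, Ergodic Theory Dynam. Systems 11 (1991), 619--631.

\bibitem{bfl}
O. Bernardi, A. Florio and M. Leguil, \emph{Birkhoff attractors of dissipative billiards}, Ergodic Theory Dynam. Systems 45 (2025).

\bibitem{bir32}
G.~D. Birkhoff, \emph{Sur quelques courbes ferm\'ees remarquables}, Bull. Soc. Math. France 60 (1932), 1--26.

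\bibitem{cha34}
M. Charpentier, \emph{Sur quelques propri\'et\'es des courbes de M. Birkhoff}, Bull. Soc. Math. France 62 (1934), 193--224.

\bibitem{douOes80}
A. Douady and J. Oesterl\'e, \emph{Dimension de Hausdorff des attracteurs}, C. R. Acad. Sci. Paris S\'er. A 290 (1980), 1135--1138.

\bibitem{fed69}
H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{her83}
M.~R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol.~1}, Ast\'erisque 103--104 (1983).

\bibitem{kenYor01}
J. Kennedy and J.~A. Yorke, \emph{Topological horseshoes}, Trans. Amer. Math. Soc. 353 (2001), 2513--2530.

\bibitem{leC88}
P. Le Calvez, \emph{Propri\'et\'es des attracteurs de Birkhoff}, Ergodic Theory Dynam. Systems 8 (1988), 241--310.

\bibitem{mat12}
S. Matsumoto, \emph{Prime end rotation numbers of invariant separating continua of annular homeomorphisms}, Proc. Amer. Math. Soc. 140 (2012), 839--845.

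\bibitem{pps18}
A. Passeggi, R. Potrie and M. Sambarino, \emph{Rotation intervals and entropy on attracting annular continua}, Geom. Topol. 22 (2018), 2145--2186.

\bibitem{pasTal}
A. Passeggi and F.~A. Tal, \emph{Conditions implying annular chaos}, preprint (2023).

\bibitem{yom87}
Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\end{thebibliography}
\end{document}
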